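\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\WH}{\mathrm{WH}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}

\begin{document}

\title[Whitney triangulations and Whitney cycles]{Smoothly stratified spaces, Whitney triangulations and Whitney cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

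\begin{abstract}
We disprove the conjecture, attributed to Thom, that every Whitney stratified set has a Whitney triangulation. We also disprove Goresky's conjecture that Whitney cycles up to cobordism compute homology, and the smooth version of Whitney's fibering conjecture. An explicit topological $3$-sphere in $\R^4$, with two strata, has no Whitney stratification with simply connected strata, and it has uncountably many cobordism classes of Whitney $1$-cycles. We then prove a general rigidity theorem. After an arbitrarily small Whitney regular deformation of a compact pseudomanifold, a Whitney stratified subset can approach a stratum of depth one only at isolated points or with the dimension count of a transverse intersection. It follows that all Whitney realizations of a compact smoothly stratified pseudomanifold have Whitney triangulations if and only if its singular strata are points. For normal oriented pseudomanifolds of depth one we determine exactly which homology classes of degree at least two are carried by Whitney cycles in every realization.
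\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Motivation and main results}

A smooth manifold has a triangulation by smoothly embedded simplices \cite{Whd}. This theorem lets one move between differential and piecewise linear topology, and the same passage is needed for singular spaces. For instance, Albin, Banagl and Piazza \cite{ABP} compare the signature operator of a smoothly stratified Witt space with the Siegel-Sullivan orientation, which is defined in the PL category. They first show that their smooth atlas stratified spaces are the same objects as Thom-Mather spaces, manifolds with fibered corners, and Whitney stratified subsets of Euclidean space. They then reach the PL category through the triangulations of Goresky \cite{Gor78}. The open simplices of such a triangulation are smooth, but nothing is asserted about the limits of their tangent spaces along their faces.

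For a Whitney stratified set $X\subset\R^N$ one wants more, namely that subdivisions, cycles and local trivializations be as regular as $X$ itself. This is the content of three classical conjectures; see \cite{Tro} for background, and Sections \ref{sec:whitney} and \ref{sec:tri} for precise definitions.
\begin{itemize}
\item[(T)] $X$ has a \emph{Whitney triangulation}, that is, a triangulation whose open simplices form a Whitney stratification. This is usually attributed to Thom. A weaker form asks for a Whitney cellulation.
\item[(H)] The natural map $\WH_d(X)\to H_d(X)$, from cobordism classes of Whitney stratified cycles to homology, is a bijection. This is due to Goresky \cite{Gor76,Gor81}.
\item[(F)] Near a point of a stratum $Y$, the set $X$ is fibered by copies of $Y$ whose tangent planes converge to those of $Y$. This is the smooth version of the fibering conjecture of Whitney \cite{Whi65}.
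\end{itemize}
Shiota \cite{Shi} proved (T) for semialgebraic sets, and Czapla \cite{Cza} for definable sets. Goresky proved (H) for manifolds, and proved its cohomological analogue for Whitney stratified sets \cite{Gor81}. Parusi\'nski and P\u{a}unescu \cite{PP} proved Whitney's original conjecture, which asks for a suitable stratification of an analytic variety. For general Whitney stratified sets, affirmative answers have been asserted for (F), for (H) and for cellulations; see Remark \ref{rk:conflict}.

We show that all three conjectures are false. Our results are the following.

\begin{itemize}
\item There is an explicit compact Whitney stratified set $X\subset\R^4$, homeomorphic to $S^3$, whose strata are a circle and its complement, and which has \emph{no Whitney stratification with simply connected strata}. In particular it has no Whitney triangulation or cellulation, even with cells of class $C^1$. Moreover $\WH_1(X)$ is uncountable, although $H_1(X)=0$. For a union of two such spheres the map $\WH_2\to H_2\cong\Z$ is zero (Theorem \ref{thm:sphere}).

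\item Every compact Whitney stratified pseudomanifold has arbitrarily small Whitney regular deformations, in a larger Euclidean space, which are \emph{rigid} along any given compact subset of its strata of depth one (Theorem \ref{thm:rigid}). Rigidity along $Y$ forces transversality. If $S\subset\overline Z$ are strata of a Whitney substratified set, with $S\subset Y$, $Z\subset X_\reg$ and $\dim S\geq1$, then
\begin{equation}\label{eq:intro}
 \dim Z-\dim S\ \geq\ \dim X-\dim Y
\end{equation}
(Corollary \ref{cor:transverse}).

\item All Whitney realizations of a compact smoothly stratified pseudomanifold have Whitney triangulations \emph{if and only if its singular strata are points}. The same holds for cellulations (Theorem \ref{thm:tri}).

\item At a stratum $Y$ of depth one, (F) holds in all realizations if and only if $\dim Y\leq1$ (Theorem \ref{thm:fib}).

\item Let $X$ be a compact oriented normal pseudomanifold of depth one, and let $d\geq2$. A class in $H_d(X)$ is carried by a Whitney cycle in every realization if and only if, modulo the homology of the singular set, it is Poincar\'e dual to a cohomology class away from finitely many singular points (Theorem \ref{thm:homology}). This condition fails for the class of an algebraic cycle on a normal projective fourfold (Corollary \ref{cor:quadric}).
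\end{itemize}

The mechanism is as follows. Near $Y$ the regular part of $X$ fibers over $Y\times(0,r_0)$, with the link as fiber. Whitney's condition says that this bundle has a connection which is asymptotically horizontal in the ambient space. It restricts neither the curvature of the connection nor the intrinsic size of the fibers. We give the connection some holonomy and then stretch the fibers by corrugation. Any submanifold of bounded slope must then follow the connection so closely that it follows the holonomy too, and this forces its dimension up.

\subsection{Organization of the paper}

{\bf Section \ref{sec:whitney}} contains the definitions and two elementary lemmas. {\bf Section \ref{sec:prelude}} treats the three-sphere by a direct computation; the later sections do not depend on it. {\bf Section \ref{sec:rigid}} proves the rigidity theorem. It is applied to triangulations and fiberings in {\bf Section \ref{sec:tri}} and to Whitney cycles in {\bf Section \ref{sec:hom}}.

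\subsection{Further remarks}

\begin{remark}\label{rk:conflict}
Murolo, du Plessis and Trotman \cite{MPT} assert (F), together with the local existence of Whitney regular wings, for all Whitney stratifications. Murolo and Trotman \cite{MT} deduce from this the existence of Whitney cellulations, and (H). Our theorems contradict these assertions in that generality. We do not attempt to locate the step at which those arguments fail. The example of Section \ref{sec:prelude} is given by one formula, and the absence of wings in it follows from Stokes' theorem. Our results say nothing against the corresponding statements for subanalytic or definable sets.
\end{remark}

\begin{remark}
Increasing lengths by small oscillations is Nash's idea, and Section \ref{sec:rigid} uses his embedding theorem \cite{Nas}. Embedding the Riemannian approximations of a sub-Riemannian metric in this way is familiar in metric geometry; see \cite{LeD}. Lemma \ref{lem:local} is a stable form of the Chow-Rashevskii argument, in the spirit of \cite{Gro}. Ferrarotti \cite{Fer} observed that Whitney stratified sets can have infinite volume. The positive half of Theorem \ref{thm:homology} adapts the transversality argument behind Goresky's theorem on cocycles \cite{Gor81}.
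\end{remark}

\begin{remark}
Our deformations preserve the Thom-Mather isomorphism type, so the results of \cite{ABP} are unaffected. What fails is the extension to \emph{subspaces} of the equivalence between Thom-Mather spaces and Whitney stratified sets, once the embedding is fixed. The inequality \eqref{eq:intro} is the dimension count satisfied by the normally non-singular inclusions along which \cite{ABP} defines Gysin maps. It is also the allowability condition for the zero perversity \cite{GM}.
\end{remark}

\subsection{Notation}

Submanifolds are embedded and have no boundary. Smooth means $C^\infty$. We write $H_*$ for Borel-Moore homology with integer coefficients, which is ordinary homology for compact polyhedra.

\section{Whitney stratified spaces}\label{sec:whitney}

\subsection{Regularity}

Let $S,Z\subset\R^N$ be disjoint $C^1$ submanifolds. We say that $Z$ is {\bf regular over $S$} at $p\in S$ if
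\begin{equation}\label{eq:b}
 \dist\Big(\frac{x-y}{|x-y|},\,T_xZ\Big)\longrightarrow0
 \quad\text{as $x\in Z$ and $y\in S$ tend to $p$.}
\end{equation}
This is Whitney's condition (b). It is invariant under $C^1$ diffeomorphisms of the ambient space. It implies condition (a), namely $\dist(w,T_xZ)\to0$ for every $w\in T_pS$.

Near $p$ the manifold $S$ is a graph over $T_pS$. Hence there is a Lipschitz retraction $\sigma$ onto $S$, defined near $p$, with $x-\sigma(x)\perp T_pS$. For $x\notin S$ put
\[
 \nu(x)=\frac{x-\sigma(x)}{|x-\sigma(x)|}.
\]
Conditions (a) and (b) immediately give the following.

\begin{lemma}\label{lem:frame}
Let $Z$ be regular over $S$ at $p\in S\cap\overline Z$. The distance to $T_xZ$ of the unit vectors of $T_pS\oplus\R\nu(x)$ tends uniformly to zero as $x\to p$ in $Z$. In particular $\dim Z>\dim S$.
\end{lemma}

A {\bf Whitney stratification} of a compact set is a finite partition into connected $C^1$ submanifolds, each regular over all the others, such that the closure of a stratum is a union of strata. We write $S<Z$ if $S\subset\overline Z\setminus Z$. If a finite partition of a compact set into smooth submanifolds satisfies \eqref{eq:b}, then the connected components of its pieces form a Whitney stratification \cite[Chapter II, \S5]{GWPL}.

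The letter $X$ will denote a compact Whitney stratified set with \emph{smooth} strata. It is a {\bf pseudomanifold} of dimension $n$ if the union $X_\reg$ of its $n$-dimensional strata is dense and the remaining strata, whose union is $X_\sing$, have dimension at most $n-2$. A singular stratum $Y$ has {\bf depth one} if every stratum $Z>Y$ lies in $X_\reg$. A singular stratum of maximal dimension has depth one.

\begin{defn}
A {\bf realization} of $X$ is a homeomorphism onto a Whitney stratified subset of a Euclidean space which maps each stratum diffeomorphically onto a smooth stratum.

A {\bf regular deformation} of $X\subset\R^N$ is a continuous map $F:X\to\R^m$, smooth on each stratum, such that the manifolds
\[
 \{(x,tF(x),t):x\in S,\ t\in\R\},\qquad S\text{ a stratum of }X,
\]
are regular over one another. We denote the graph of $F$ by $X_F\subset\R^{N+m}$.
\end{defn}

The graph $X_F$ is a realization of $X$. By the first isotopy lemma \cite{Mat} it is isomorphic to $X$ as a Thom-Mather space. Every compact Thom-Mather space can be embedded as a Whitney stratified set \cite{Gor76,Teu}. Our results therefore apply to all compact smoothly stratified pseudomanifolds in the sense of \cite{ABP}.

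\subsection{Triangulations and cycles}

\begin{defn}
A {\bf Whitney triangulation} of $X$ is a homeomorphism from a finite simplicial complex onto $X$ such that the images of the open simplices form a Whitney stratification. A {\bf Whitney cellulation} is defined in the same way with a finite regular CW complex.
\end{defn}

\begin{defn}[{cf.\ \cite{Gor81}}]
A {\bf Whitney substratified set} of $X$ is a compact Whitney stratified set $W\subset X$ each of whose strata lies in a stratum of $X$. A {\bf Whitney $d$-cycle} is such a set, of dimension at most $d$, together with a class $\gamma\in H_d(W)$. Two cycles $(W_0,\gamma_0)$ and $(W_1,\gamma_1)$ are {\bf cobordant} if there is a Whitney substratified set $W\subset X\times\R$, of dimension at most $d+1$, which contains $W_0\times\{0\}$ and $W_1\times\{1\}$ and in which the two classes are homologous. We write $\WH_d(X)$ for the quotient by the equivalence relation so generated.
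\end{defn}

These definitions are deliberately permissive, which strengthens the negative results. We allow $C^1$ strata, we do not ask that a triangulation refine the given stratification, and we omit the collars which Goresky requires of a cobordism. In the positive results all strata will be smooth and will lie in strata of $X$.

\subsection{The tube around a stratum of depth one}\label{subsec:tube}

Let $X\subset\R^N$ be a pseudomanifold of dimension $n$. Let $Y$ be a stratum of depth one, of dimension $k$ and codimension $c=n-k\geq2$. In a tubular neighborhood of $Y$ let $\pi$ be the orthogonal projection onto $Y$, and put
\[
 r(x)=|x-\pi(x)|,\qquad e(x)=\frac{x-\pi(x)}{r(x)}.
\]
Fix a relatively compact open set $Y_0\subset Y$. For $r_0$ small, the tube of radius $r_0$ over $Y_0$ meets $X_\sing$ only in $Y_0$. Let $M$ be its intersection with $X_\reg$. The map
\[
 P=(\pi,r):M\longrightarrow B=Y_0\times(0,r_0)\subset\R^{N+1}
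\]
is proper. A {\bf connection} is a smooth bundle map $h:P^*TB\to TM$ with $dP\circ h=\mathrm{id}$. The vertical part of $\xi\in TM$ is then
\[
 \theta_h\xi=\xi-h(dP\,\xi).
\]
Let $\iota_x:T_{P(x)}B\to\R^N$ be the isometry $\iota_x(v,\tau)=v+\tau e(x)$.

\begin{lemma}\label{lem:conn}
For $r_0$ small, $P$ is a submersion, and there is a connection $h^0$ with $\|h^0_x-\iota_x\|\to0$ uniformly as $r(x)\to0$.
\end{lemma}

\begin{proof}
Let $\mathrm{pr}_x$ be the orthogonal projection onto $T_xM$. Conditions (a) and (b) and the compactness of $\overline{Y_0}$ give $\|\mathrm{pr}_x\iota_x-\iota_x\|\to0$ uniformly. In the ambient tube $dP$ is bounded and $dP\circ\iota=\mathrm{id}+O(r)$. So we may take $h^0=\mathrm{pr}\circ\iota\circ(dP\circ\mathrm{pr}\circ\iota)^{-1}$.
\end{proof}

\section{Prelude: The three-sphere}\label{sec:prelude}

\subsection{The example}

Identify $S^3\times\R$ with $\R^4\setminus\{0\}$ by $(x,u)\mapsto e^ux$. Let $Y\subset S^3$ be a great circle, with tubular coordinates $(y,re^{i\phi})\in\R/\Z\times\C$, $r<1$. Estimates will refer to the flat metric $dy^2+dr^2+r^2d\phi^2+du^2$. In this section $P=(y,r)$.

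Choose a dense sequence $(y_j)_{j\geq1}$ in $\R/\Z$ and let $r_j=4^{-j}$. Near the point $(y_j,r_j)$ of the $(y,r)$-strip define polar coordinates $(\rho,\psi)$ by
\[
 (y-y_j)+i(r-r_j)=r_j\,\rho\,e^{i\psi}.
\]
The discs $D_j=\{\rho\leq\frac12\}$ are pairwise disjoint. Since $1/r_j$ is an integer, the angle
\[
 \Theta_j=\psi+\phi/r_j\in\R/2\pi\Z
\]
is well defined over the punctured disc $D_j$. Fix a smooth function $\chi$ with support in $(\frac18,\frac12)$ which equals $1$ on $[\frac15,\frac25]$. Put $N_j=r_j^{-5}$ and define $F:S^3\to\R$ by
\begin{equation}\label{eq:F}
 F=r_j^3\,\chi(\rho)\sin(N_j\Theta_j)\ \text{ on }P^{-1}(D_j),\qquad F=0\ \text{ elsewhere.}
\end{equation}
This function is continuous, is smooth off $Y$, and is $O(r^3)$. Throughout this section $X\subset\R^4$ is its graph, with strata $Y$ and $X_\reg=X\setminus Y$. The link of $Y$ is a circle, so $X$ is a Witt space.

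\begin{lemma}\label{lem:sphere-reg}
$X_\reg$ is regular over $Y$.
\end{lemma}

\begin{proof}
Let $\widetilde\chi$ be smooth, supported in $(\frac18,\frac12)$ and equal to $1$ on the support of $\chi$. Over $D_j$ put
\[
 \xi_y=\pa_y-r_j\,\widetilde\chi(\rho)\,(\pa_y\psi)\,\pa_\phi,\qquad
 \xi_r=\pa_r-r_j\,\widetilde\chi(\rho)\,(\pa_r\psi)\,\pa_\phi,
\]
and elsewhere put $\xi_y=\pa_y$, $\xi_r=\pa_r$. On the support of $\widetilde\chi$ we have $|d\psi|\leq8/r_j$ and $|\pa_\phi|=r$. So the correction terms have length $O(r)$. Both fields annihilate $\Theta_j$ on the support of $\chi$. When applied to $F$ they therefore differentiate only $\chi(\rho)$, and $\xi_yF$ and $\xi_rF$ are $O(r^2)$.

Lifted to the graph, they are thus tangent vectors to $X_\reg$ of the form
\begin{equation}\label{eq:lifts}
 \xi_y=\pa_y+O(r),\qquad \xi_r=\pa_r+O(r).
\end{equation}
The secant from a point $y'\in Y$ to a nearby point of $X_\reg$ is $(y-y')\pa_y+r\pa_r+F\pa_u$. It differs from the tangent vector $(y-y')\xi_y+r\xi_r$ by $O(r)$ times its own length.
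\end{proof}

\subsection{The absence of wings}

By a {\bf wing} we mean a continuous map $w$ from $[0,1]^2$ to a Euclidean space which is $C^1$, with bounded derivative, on the open square. Its {\bf edge} is the path $w(\cdot,0)$.

\begin{lemma}\label{lem:wing}
Let $S<Z$ be strata of dimensions $1$ and $2$ of a Whitney stratified set, and let $p\in S$. In any neighborhood of $p$ there is a wing whose edge parametrizes an arc of $S$ around $p$, and which maps the rest of the square into $Z$.
\end{lemma}

\begin{proof}
After a $C^1$ change of coordinates $(x_1,x')$, we may assume that $p=0$ and that $S$ is the $x_1$-axis. By Lemma \ref{lem:frame}, near $p$ the plane $T_xZ$ is close to the span of the axis and of $x'/|x'|$. So $(x_1,|x'|)$ restricts near $p$ to a local diffeomorphism on $Z$, and its local inverses have derivative of norm at most $2$.

Near $p$ we have $\overline Z\setminus Z=S$. Hence, for small $\eps$, the map
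\[
 (x_1,|x'|):Z\cap\{|x_1|<\eps,\ |x'|<\eps\}\longrightarrow(-\eps,\eps)\times(0,\eps)
\]
is proper. It is therefore a nonempty covering of a rectangle, and has a section. The section extends continuously by the identity of $S$. Restrict it to a smaller closed rectangle.
\end{proof}

\begin{prop}\label{prop:nowing}
If $w:[0,1]^2\to X$ is a wing with $w^{-1}(Y)=[0,1]\times\{0\}$, then its edge is constant.
\end{prop}

\begin{proof}
Fix a smooth function $g$ with support in $(\frac15,\frac25)$ and with integral $1$. Define a $2$-form on $X_\reg$, supported over $D_j$, by
\[
 \omega_j=\frac1\pi\,g(\rho)\cos^2(N_j\Theta_j)\,d\rho\wedge d\Theta_j .
\]
Where $g\neq0$, the equation of the graph gives $du=r_j^3N_j\cos(N_j\Theta_j)\,d\Theta_j$. Since $|d\rho|=1/r_j$, it follows that
\begin{equation}\label{eq:small}
 \omega_j=\frac{g(\rho)\cos(N_j\Theta_j)}{\pi r_j^3N_j}\,d\rho\wedge du,\qquad\text{and so}\qquad|\omega_j|\leq Cr_j .
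\end{equation}
On the other hand let $G(\rho)=-\int_\rho^\infty g$, which is constant near $\rho=0$ and vanishes for $\rho\geq\frac25$. Writing $\cos^2t=\frac12(1+\cos2t)$, we find $\omega_j=P^*\alpha_j+d\lambda_j$, where
\[
 \alpha_j=\frac1{2\pi}\,g(\rho)\,d\rho\wedge d\psi,\qquad
 \lambda_j=\frac{G(\rho)}{2\pi r_j}\,d\phi-\frac{g(\rho)\sin(2N_j\Theta_j)}{4\pi N_j}\,d\rho .
\]
The form $\alpha_j$ has support in $D_j$ and integral $1$. The form $\lambda_j$ is smooth on $X_\reg$ and is supported in the compact set $P^{-1}(D_j)$.

Suppose that the edge of $w$ is not constant. Pass to a small rectangle along the bottom side of the square. We may then assume that $w$ takes values in a coordinate region where $y$ is real valued, and that the ends of the edge have coordinates $a<b$. After decreasing the height of the rectangle, the values of $y$ on the two vertical sides lie within $(b-a)/4$ of $a$ and of $b$. On the top side $r$ has a positive lower bound.

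There are infinitely many $j$ with $y_j$ in the middle third of $[a,b]$. For all large such $j$, the image under $P\circ w$ of the boundary of the rectangle misses $D_j$ and winds once around it. Hence $\int w^*P^*\alpha_j=\pm1$. Also $w^*\lambda_j$ has compact support in the open rectangle, so $\int w^*d\lambda_j=0$. Thus $\int w^*\omega_j=\pm1$. But $dw$ is bounded, so these integrals tend to zero by \eqref{eq:small}. This is a contradiction.
\end{proof}

\subsection{Consequences}

Let $f\geq0$ be a smooth function on $S^3$ which vanishes exactly on $Y$. Let $X'$ be the image of $X$ under the ambient diffeomorphism $(x,u)\mapsto(x,u+f(x))$. Then $X\cap X'=Y$, and $X\cup X'$ is a Whitney stratified pseudomanifold with three strata.

\begin{thm}\label{thm:sphere}
The Whitney stratified sphere $X\subset\R^4$ has the following properties.
\begin{enumerate}
\item Every Whitney stratification of the set $X$ has a stratum with infinite fundamental group. In particular $X$ has no Whitney triangulation and no Whitney cellulation.
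\item $\WH_1(X)$ is uncountable, whereas $H_1(X)=0$.
\item $H_2(X\cup X')\cong\Z$, and every Whitney $2$-cycle in $X\cup X'$ is homologous to zero.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Consider any Whitney stratification of $X$. No stratum of dimension at least two contains an arc of $Y$, since a $C^1$ chart of that stratum straightening the arc would give a wing forbidden by Proposition \ref{prop:nowing}. The three-dimensional strata are open in $X$ by invariance of domain, and so they miss $Y$.

The strata are locally closed and finite in number, so one of them, $S$, contains an arc of $Y$. Then $\dim S=1$, and $S$ coincides with $Y$ near an interior point $p$ of the arc. By Lemma \ref{lem:wing} and Proposition \ref{prop:nowing} there is no two-dimensional stratum $Z>S$. So if $U$ is a small cylindrical neighborhood of $p$ in $X$, the connected set $U\setminus Y$ is covered by three-dimensional strata. It therefore lies in a single one. This stratum is contained in $X\setminus Y$ and contains a meridian of $Y$, which has infinite order in $\pi_1(X\setminus Y)$.

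(2) Let $(W_0,\gamma_0)$ be a Whitney $1$-cycle. For $y\in Y$ not a vertex of $W_0$, let $m_0(y)\in\Z$ be the multiplicity with which $\gamma_0$ runs along $Y$ at $y$. It is zero if $y\notin W_0$. We claim that cobordant cycles have the same multiplicity function outside a finite set.

Let $W\subset X\times\R$ be a cobordism from $(W_0,\gamma_0)$ to $(W_1,\gamma_1)$. Let $\Sigma$ be the intersection of $Y\times\R$ with the closure of $W\cap(X_\reg\times\R)$. It is a union of strata of $W$ of dimension at most one. Each one-dimensional stratum of $\Sigma$ lies in the closure of a two-dimensional stratum contained in $X_\reg\times\R$. Apply Lemma \ref{lem:wing}, project the wing to $X$, and apply Proposition \ref{prop:nowing}. This shows that $y$ is constant on each stratum of $\Sigma$, so that $\Sigma$ projects to a finite subset of $Y$.

Let $J\subset Y$ be an open arc which avoids this finite set and the vertices of $W_0$ and $W_1$. Then $W_J=W\cap(J\times\R)$ is open in $W$ and projects properly to $J$. The composition
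\[
 H_1(W)\longrightarrow H_1(W_J)\longrightarrow H_1(J)=\Z
\]
sends the class of $\gamma_i$ to the value of $m_i$ on $J$. This proves the claim.

Now let $[a,b]$ be any arc of $Y$. Attach to its ends integral curves of $\xi_r$ running from $r=0$ to $r=\frac12$ in the discs $y=a$ and $y=b$. They are regular over the end points of the arc by \eqref{eq:lifts}. Join their outer ends by a smooth arc in the torus $r=\frac12$. The result is a Whitney $1$-cycle whose multiplicity function is the characteristic function of $[a,b]$. Different arcs give different elements of $\WH_1(X)$.

(3) The Mayer-Vietoris sequence gives $H_2(X\cup X')\cong H_1(Y)=\Z$. Let $(W,\gamma)$ be a Whitney $2$-cycle. The class $\gamma$ is carried by the closure of the two-dimensional strata of $W$. By Lemma \ref{lem:wing} and Proposition \ref{prop:nowing}, applied in $X$ and in $X'$, this closure meets $Y$ in a finite set. So it misses some $y\in Y$. The complement of $y$ in $X\cup X'$ consists of two copies of $\R^3$ glued along a line, and is contractible.
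\end{proof}

\begin{remark}
By \eqref{eq:lifts}, $X$ satisfies Verdier's condition (w) as well. Its strata can also be made real analytic. By Whitney's approximation theorem there is a real analytic function $F_1$ on $S^3\setminus Y$ with $|F_1-F|+|dF_1-dF|=O(r^3)$. The estimates \eqref{eq:lifts} hold on its graph. The vertical projection between the two graphs has bounded derivative on the regular parts, so Proposition \ref{prop:nowing} holds there too.
\end{remark}

\section{Rigid realizations}\label{sec:rigid}

We return to a general pseudomanifold $X\subset\R^N$ and to the notation of \S\ref{subsec:tube}.

\begin{defn}\label{def:rigid}
Let $Y$ be a stratum of depth one and codimension $c$. We say that $X$ is {\bf rigid} at $p\in Y$ if the following holds. Suppose that
\begin{enumerate}
\item $x_i\in X_\reg$ converge to $p$, and $e(x_i)$ converge to $e_\infty$;
\item $Z_i$ is a $t$-dimensional $C^1$ submanifold of $X_\reg$ which contains $x_i$ and is a relatively closed subset of the open ball with center $x_i$ and radius $r(x_i)^2$;
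\item $\Pi\subset T_pY\oplus\R e_\infty$ is a linear subspace of dimension $j\geq2$ such that $\sup_{x\in Z_i}\dist(w,T_xZ_i)\to0$ for every $w\in\Pi$.
\end{enumerate}
Then $t\geq j+c-1$.
\end{defn}

In other words, a submanifold which is asymptotically tangent to two or more horizontal directions must have, in addition, as many dimensions as the whole link.

\begin{thm}\label{thm:rigid}
Let $X$ be a compact Whitney stratified pseudomanifold of dimension $n$, and let $C$ be a compact subset of the union of its strata of depth one. There is a regular deformation $F:X\to\R^{n(3n+11)}$, arbitrarily small in the uniform norm and vanishing on $X_\sing$, such that $X_F$ is rigid at every point of $C$.
\end{thm}

Strata of depth one are open in $X_\sing$, so $C$ meets each of them in a compact set. We can treat these sets separately, in disjoint tubes. So assume $C\subset Y$, and assume $k\geq1$, since otherwise the condition is empty. Choose open sets with $C\subset Y_1\Subset Y_0\Subset Y$, and form $P:M\to B$ as in \S\ref{subsec:tube}. Its fibers have dimension $l=c-1$.

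\subsection{Creating holonomy}

Let $h$ be a connection and let $\cO\subset M$ be open. Let $v=(v_1,\dots,v_j)$ be an orthonormal frame in $\R^{N+1}$, with $2\leq j\leq k+1$. A $C^1$ submanifold $Z$ of $\cO$ is {\bf $(h,v,\eps,\delta)$-horizontal} if it is closed in $\cO$ and if at each $x\in Z$ there are vectors $\xi_1,\dots,\xi_j\in T_xZ$ with
\begin{equation}\label{eq:hor}
 |dP\,\xi_i-v_i|<\eps,\qquad|\theta_h\xi_i|<\delta .
\end{equation}
We call $\cO$ a {\bf box} if there is a smooth map $z:\cO\to\R^l$ which restricts to a local diffeomorphism on every fiber of $P$.

\begin{lemma}\label{lem:local}
There is $\eps\in(0,1)$, depending only on $n$, with the following property. Let $K$ be a compact subset of a box $\cO$, let $v$ be a frame as above, and let $h'$ be a connection. Then there are connections $h$, arbitrarily close to $h'$ in the uniform norm and equal to $h'$ outside a compact subset of $\cO$, such that for some $\delta>0$ every $(h,v,\eps,\delta)$-horizontal submanifold of $\cO$ which meets $K$ has dimension at least $j+l$.
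\end{lemma}

\begin{proof}
{\bf Step 1}: The connection.

Fix a smooth map $a:\R\to\R^l$ of period $l+1$ such that $a(0)=0$ and $a(1),\dots,a(l)$ is the standard basis. Let $\kappa$ be a smooth function with compact support in $\cO$ which equals $1$ on a compact neighborhood $K'$ of $K$. For $b\in\R^l$ let $V(b)$ be the vertical vector field with $dz\,V(b)=b$. Given $\mu,\eta\in(0,1)$, put $\beta_i=\langle P,v_i\rangle/\eta$ and
\[
 h(w)=h'(w)+\mu\,\kappa\,\langle w,v_2\rangle\,V\big(a(\beta_1)\big).
\]
This is a connection, and $\|h-h'\|=O(\mu)$ uniformly in $\eta$. Fix $\mu$ as small as required. The numbers $\eta$ and $\delta<1$ will be chosen below. Constants denoted by $C_1$ are independent of $\eta$, of $\delta$, and of the submanifold and the point under consideration.

{\bf Step 2}: Flows on a horizontal submanifold.

Let $Z$ be $(h,v,\eps,\delta)$-horizontal and let $x_0\in Z\cap K$. Give $Z$ a smooth structure compatible with its $C^1$ structure. The conditions \eqref{eq:hor} are open and convex in $\xi_i$. A partition of unity therefore gives smooth vector fields $\xi_1,\dots,\xi_j$ on $Z$ which satisfy them. On $K'$ we have $|\xi_i|\leq2\|h\|+1\leq C_1$.

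Consider a path which starts at $x_0$ and follows the fields $\pm\eta\xi_i$, one after another, for a total time of at most $T=4n+3$. As long as it stays in $K'$, its length is at most $C_1T\eta$. So for small $\eta$ it cannot leave $K'$. Since $Z\cap K'$ is compact, all such paths exist. Their end points depend continuously on the flow times.

Extend $A=dz\circ h'$ by zero on the normal spaces of $B$, so that it becomes a smooth map $\cO\to\operatorname{Hom}(\R^{N+1},\R^l)$. Put
\[
 \zeta=\frac1{\mu\eta}\Big(z-z(x_0)-A(x_0)\big(P-P(x_0)\big)\Big):\cO\longrightarrow\R^l .
\]
On $K'$ the decomposition $\xi=h(dP\,\xi)+\theta_h\xi$ gives
\[
 dz\,\xi=A\,dP\,\xi+\mu\,a(\beta_1)\langle dP\,\xi,v_2\rangle+dz\,\theta_h\xi .
\]
Along our paths $\|A-A(x_0)\|\leq C_1\eta$. Hence, while a path follows $\pm\eta\xi_i$,
\begin{equation}\label{eq:system}
 |\dot\beta_m\mp\delta_{im}|<\eps\quad(1\leq m\leq j),\qquad
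 |\dot\zeta-a(\beta_1)\dot\beta_2|\leq C_1\frac{\eta+\delta}\mu .
\end{equation}
Choose $\eta$ and $\delta$ so small that the last bound is less than $\eps$.

{\bf Step 3}: A family of paths.

Let $\tau\in[0,l+1)$ be such that $\beta_1(x_0)+\tau$ is a multiple of $l+1$. Given $(t,s)\in[-1,1]^j\times[-1,1]^l$, start at $x_0$ and proceed as follows.
\begin{itemize}
\item Follow $\eta\xi_1$ for time $\tau$.
\item For $m=1,\dots,l$ in turn, follow $\eta\xi_1$ for time $1$ and then $\eta\xi_2$ for time $s_m$.
\item Follow $\eta\xi_1$ for time $1$ and then $\eta\xi_2$ for time $t_2-\sum_ms_m$.
\item Follow $\eta\xi_i$ for time $t_i$, for $i=3,\dots,j$, and finally $\eta\xi_1$ for time $t_1$.
\end{itemize}
The total time is at most $4l+j+3\leq T$. The end point defines a continuous map $E:[-1,1]^{j+l}\to Z$.

Suppose for a moment that the errors in \eqref{eq:system} were zero. Then $\zeta$ would change only along the $\xi_2$-segments, on which $a(\beta_1)$ would take the successive values $a(1),\dots,a(l),0$. The value of $(\beta,\zeta)$ at the end point would be $(t,s)+q_0$, with $q_0\in\R^{j+l}$ independent of $(t,s)$.

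Along the actual path each $\beta_m$ differs from its ideal value by at most $\eps T$. Consequently $\zeta$ differs from its ideal value by at most
\[
 \eps T\big(1+\|a\|_\infty+T\|a'\|_\infty\big).
\]
Choose $\eps$, depending only on $n$, so that this is at most $\frac12$. Then $(\beta,\zeta)\circ E-q_0$ differs from the identity of $[-1,1]^{j+l}$ by at most $\frac12$ in each coordinate. By Brouwer's fixed point theorem its image contains $[-\frac12,\frac12]^{j+l}$. So the $C^1$ map $(\beta,\zeta):Z\to\R^{j+l}$ has an image of positive measure, and $\dim Z\geq j+l$.
\end{proof}

Fix $\eps$ as in the lemma. Choose a locally finite cover of $M$ by relatively compact boxes $\cO_\alpha$ with
\begin{equation}\label{eq:diam}
 \operatorname{diam}\cO_\alpha\leq\inf_{\cO_\alpha}r^3,
\end{equation}
and compact sets $K_\alpha\subset\cO_\alpha$ which still cover $M$. Choose a finite set $\mathcal V$ of orthonormal frames such that every orthonormal $j$-frame in $\R^{N+1}$, with $2\leq j\leq k+1$, lies within $\eps/2$ of a member of $\mathcal V$.

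\begin{prop}\label{prop:global}
There are a connection $h$ with $\|h-h^0\|\leq r$ and numbers $\delta_\alpha>0$ with the following property. For every $\alpha$ and every $j$-frame $v\in\mathcal V$, each $(h,v,\eps,\delta_\alpha)$-horizontal submanifold of $\cO_\alpha$ which meets $K_\alpha$ has dimension at least $j+l$.
\end{prop}

\begin{proof}
Enumerate the pairs $(\alpha,v)$ by $m=1,2,\dots$. Apply Lemma \ref{lem:local} to $h^{m-1}$ and the $m$-th pair, obtaining a connection $h^m$ and a number $\delta^{(m)}$. We may arrange that, pointwise,
\[
 \|h^m-h^{m-1}\|\leq2^{-m}\min\big(r,\ \delta^{(1)}/4,\dots,\delta^{(m-1)}/4\big).
\]
The supports of these changes form a locally finite family. So the $h^m$ converge to a smooth connection $h$, with $\|h-h^0\|\leq r$ and $\|h-h^m\|\leq\delta^{(m)}/4$.

The vectors in \eqref{eq:hor} satisfy $|dP\,\xi_i|<2$. Hence an $(h,v,\eps,\delta^{(m)}/2)$-horizontal submanifold is $(h^m,v,\eps,\delta^{(m)})$-horizontal. Let $\delta_\alpha$ be the least of the finitely many numbers $\delta^{(m)}/2$ which belong to $\alpha$.
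\end{proof}

\subsection{Stretching the links}

Choose a smooth function $\Lambda>0$ on $M$ with $\Lambda\geq1/\delta_\alpha$ on each $\cO_\alpha$.

\begin{lemma}\label{lem:stretch}
There are $r_1>0$ and a continuous map $F:X\to\R^{n(3n+11)}$ with the following properties. It is smooth on $X_\reg$, it vanishes outside $M$, and it vanishes near every point of $X_\sing\setminus Y_0$. Moreover
\begin{gather}
 |F|\leq r^3\quad\text{and}\quad\|dF\circ h\|\leq r\qquad\text{on }M,\label{eq:upper}\\
 |dF\,\xi|\geq\Lambda\,|\theta_h\xi|\qquad\text{on }M_1=P^{-1}\big(Y_1\times(0,r_1)\big).\label{eq:lower}
\end{gather}
\end{lemma}

\begin{proof}
We use the theorem of Nash \cite[Theorem 2]{Nas}: a closed smooth Riemannian $n$-manifold has a smooth isometric embedding into any ball of $\R^{m}$, where $m=n(3n+11)/2$. By doubling, the same holds for a compact domain with smooth boundary in any Riemannian $n$-manifold. Give $M$ the metric
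\[
 g(\xi,\xi)=\frac{r^2}{16}\,|dP\,\xi|^2+\Lambda^2|\theta_h\xi|^2 .
\]

Let $\chi:Y_0\to[0,1]$ be smooth, compactly supported and equal to $1$ on $Y_1$. Let $\lambda:\R\to[0,1]$ be smooth, supported in $(\frac12,2)$ and equal to $1$ on $[\frac23,\frac32]$. Fix $i_0$ with $2^{1-i_0}<r_0$, and put $r_1=2^{-i_0}$. The functions
\[
 \chi_i=(\chi\circ\pi)\,\lambda(2^ir),\qquad i\geq i_0,
\]
have compact support in $M$. Those with indices of the same parity have disjoint supports. Near each point of $M_1$ one of them is identically $1$.

Let $f_i$ be an isometric embedding, for the metric $g$, of a neighborhood of the support of $\chi_i$ into the ball of radius $\eps_i$ about $0\in\R^m$. Put
\[
 F=\Big(\sum_{i\text{ even}}\chi_if_i,\ \sum_{i\text{ odd}}\chi_if_i\Big).
\]
We have $\|df_i\circ h\|=r/4$. So if the $\eps_i$ are small enough, then $|\chi_if_i|\leq r^3/2$ and $\|d(\chi_if_i)\circ h\|\leq r/2$. This gives \eqref{eq:upper}. Near a point of $M_1$ one of the two components of $F$ equals some $f_i$, and this gives \eqref{eq:lower}. The supports of the $\chi_i$ accumulate only on the support of $\chi$, which gives the remaining assertions.
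\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Take $F$ from Lemma \ref{lem:stretch}. Its uniform norm is at most $r_0^3$, and $r_0$ may be as small as we please.

{\bf Step 1}: $F$ is a regular deformation.

Only points of $Y_0\times\R$ need to be considered. Let $x\in M$ and $y\in Y$ tend to $p\in Y_0$, and let $t$ and $t'$ converge to the same real number. Put $\ell=|x-y|+|t-t'|$. The secant
\[
 (x-y,\ tF(x),\ t-t')
\]
has length at least $\ell/2$. We have $r=r(x)\leq\ell$, and $\pi(x)-y=v+o(\ell)$ for some $v\in T_{\pi(x)}Y$ with $|v|\leq2\ell$. Thus $x-y=\iota_x(v,r)+o(\ell)$.

Let $\xi=h_x(v,r)$. By Lemma \ref{lem:conn} and Proposition \ref{prop:global}, $\xi=x-y+o(\ell)$. The vector
\[
 \big(\xi,\ t\,dF\,\xi+(t-t')F(x),\ t-t'\big)
\]
is tangent to the stratum through $(x,tF(x),t)$. By \eqref{eq:upper} it differs from the secant by $o(\ell)$. This is \eqref{eq:b}.

{\bf Step 2}: $X_F$ is rigid at each $p\in Y_1$.

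Let $x_i'=(x_i,F(x_i))$, $e_\infty$, $Z_i'$ and $\Pi$ be as in Definition \ref{def:rigid} for $X_F$. By \eqref{eq:upper}, $e_\infty$ lies in $\R^N$ and is the limit of $e(x_i)$. Choose $\alpha_i$ with $x_i\in K_{\alpha_i}$. By \eqref{eq:diam}, the sets $\cO_{\alpha_i}$ lie in $M_1$ for large $i$, and $e\to e_\infty$ uniformly on them.

By \eqref{eq:diam} and \eqref{eq:upper}, for large $i$ the graph of $F$ over $\cO_{\alpha_i}$ lies in the ball in which $Z_i'$ is closed. Hence
\[
 Z_i=\{x\in\cO_{\alpha_i}:(x,F(x))\in Z_i'\}
\]
is a closed $t$-dimensional $C^1$ submanifold of $\cO_{\alpha_i}$, and it meets $K_{\alpha_i}$.

Let $w_m=v_m'+\tau_me_\infty$, for $1\leq m\leq j$, be an orthonormal basis of $\Pi$, with $v_m'\in T_pY$. The vectors $(v_m',\tau_m)$ form an orthonormal frame in $\R^{N+1}$. Let $v\in\mathcal V$ lie within $\eps/2$ of it. By hypothesis there are, at each $x\in Z_i$, vectors $\xi_m\in T_xZ_i$ such that
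\[
 (\xi_m,\ dF\,\xi_m)\longrightarrow(w_m,0)\qquad\text{as }i\to\infty,\text{ uniformly in }x.
\]
Now $d\pi_x$ tends to the orthogonal projection onto $T_pY$, and $dr_x=\langle e(x),\cdot\rangle$. Therefore $dP\,\xi_m\to(v_m',\tau_m)$. For large $i$ we also have $|dF\,\xi_m|<1$, so that $|\theta_h\xi_m|<\delta_{\alpha_i}$ by \eqref{eq:lower}.

Thus $Z_i$ is $(h,v,\eps,\delta_{\alpha_i})$-horizontal for large $i$. Proposition \ref{prop:global} gives $t\geq j+l=j+c-1$.
\end{proof}

\subsection{Rigidity forces transversality}

\begin{prop}\label{prop:pair}
Let $X$ be rigid at $p\in Y$. Let $S\subset Y$ and $Z\subset X_\reg$ be $C^1$ submanifolds, with $p\in S\cap\overline Z$ and $\dim S\geq1$. Assume that $Z$ is regular over $S$ at $p$, and that $Z$ is closed in $X_\reg$ near $p$. Then $\dim Z\geq\dim S+c$.
\end{prop}

\begin{proof}
Choose $x_i\to p$ in $Z$ such that $e(x_i)\to e_\infty$ and $\nu(x_i)\to\nu_\infty$, where $\nu$ is as in Lemma \ref{lem:frame}. Write
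\[
 x_i-\sigma(x_i)=\big(\pi(x_i)-\sigma(x_i)\big)+r(x_i)e(x_i).
\]
Both summands have length at most $2|x_i-\sigma(x_i)|$, and the first is a chord of $Y$. Hence $\nu_\infty\in T_pY\oplus\R e_\infty$. The space $\Pi=T_pS\oplus\R\nu_\infty$ has dimension $j=\dim S+1\geq2$.

Let $Z_i$ be the part of $Z$ in the open ball of radius $r(x_i)^2$ about $x_i$. This radius is $o(|x_i-\sigma(x_i)|)$ and $\sigma$ is Lipschitz, so $\nu\to\nu_\infty$ uniformly on $Z_i$. By Lemma \ref{lem:frame} the hypotheses of Definition \ref{def:rigid} hold for large $i$. Hence $\dim Z\geq j+c-1$.
\end{proof}

\begin{cor}\label{cor:transverse}
Let $W$ be a Whitney substratified set of $X$. Let $S<Z$ be strata of $W$ with $S\subset Y$, $Z\subset X_\reg$ and $\dim S\geq1$. If $X$ is rigid at some point $p\in S$, then $\dim Z\geq\dim S+c$.
\end{cor}

\begin{proof}
We may replace $Z$ by a stratum of least dimension among those in $X_\reg$ whose closure contains $p$. By Lemma \ref{lem:frame} it is closed in $X_\reg$ near $p$, and Proposition \ref{prop:pair} applies.
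\end{proof}

\section{Triangulations and fiberings}\label{sec:tri}

\subsection{The triangulation conjecture}

\begin{thm}\label{thm:tri}
For a compact Whitney stratified pseudomanifold $X$ the following are equivalent.
\begin{enumerate}
\item All singular strata of $X$ are points.
\item Every realization of $X$ has a Whitney triangulation.
\item Every realization of $X$ has a Whitney cellulation.
\end{enumerate}
If {\rm(1)} fails, then $X_F$ has no Whitney cellulation for some arbitrarily small regular deformations $F$.
\end{thm}

\begin{proof}
Assume (1). Since (1) holds in every realization, it suffices to triangulate $X$ itself. At each singular point $p$, Lemma \ref{lem:conn} gives a vector field $\xi=h^0(\pa_r)$ with $\xi r=1$ and $\xi-e\to0$ at $p$. For small $r_1$ its flow identifies $X\cap\{0<r\leq r_1\}$ diffeomorphically with $L\times(0,r_1]$, where $L=X\cap\{r=r_1\}$.

Remove the sets $\{r<r_1\}$ from $X$. Triangulate the remaining compact manifold with boundary by smoothly embedded simplices \cite{Whd}. Then add the cones on the boundary simplices which are swept out by the flow. Away from the singular points each closed simplex is locally a smoothly embedded manifold with corners, so it is regular over its faces. The open simplices adjacent to $p$ are tangent to $\xi$, so they are regular over $p$. This proves (2), and (2) clearly implies (3).

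Now assume that (1) fails. Let $Y$ be a singular stratum of maximal dimension $k\geq1$. By Theorem \ref{thm:rigid}, after an arbitrarily small regular deformation we may assume that $X$ is rigid at all points of a nonempty open set $U\subset Y$.

Suppose that $X$ has a Whitney cellulation. The cells are locally closed and finite in number, so some cell $S$ contains a nonempty open subset of $U$. Let $p$ be a point of that subset. Near $p$ we have $X_\reg=X\setminus Y$. We shall find a $(k+1)$-dimensional submanifold $Z\subset X_\reg$, with $p\in\overline Z$, which is closed in $X_\reg$ near $p$ and regular over $Y$ at $p$. Since $c\geq2$, this contradicts Proposition \ref{prop:pair}.

If $\dim S>k$, choose ambient $C^1$ coordinates near $p$ in which both $Y$ and $S$ are linear. Take for $Z$ an open $(k+1)$-dimensional half-space in $S$ bounded by $Y$.

If $\dim S=k$, then $S$ coincides with $Y$ near $p$. As $p\in\overline{X_\reg}$, the cell $S$ is a proper face of another cell. In a regular CW complex the boundary of an $m$-cell is a sphere, and hence a union of closed $(m-1)$-cells. So $S$ is a face of a $(k+1)$-cell. The only proper face of this cell which meets a small neighborhood of $p$ is $S$. Take for $Z$ the part of this cell in such a neighborhood.
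\end{proof}

In particular, three is the least dimension of a pseudomanifold without a Whitney triangulation.

\subsection{The fibering conjecture}

A {\bf regular fibering} of $X$ at $p\in Y$ is a homeomorphism $H$ from $U\times\Gamma$ onto an open neighborhood of $p$ in $X$, where $U$ is an open neighborhood of $p$ in $Y$ and $\Gamma$ is a topological space. We require that each leaf $H(U\times\{z\})$ be a $C^1$ submanifold of a stratum, and that the tangent space at $x$ of the leaf through $x$ tend to $T_pY$ as $x\to p$. Thus we ask for the continuity of tangent planes in (F) at one point only.

\begin{thm}\label{thm:fib}
Let $Y$ be a stratum of depth one of a compact Whitney stratified pseudomanifold $X$. If $\dim Y\leq1$, then $X$ has a regular fibering at each point of $Y$. If $\dim Y\geq2$ and $C\subset Y$ is compact, there are arbitrarily small regular deformations $F$ such that $X_F$ has no regular fibering at any point of $C$.
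\end{thm}

\begin{proof}
There is nothing to prove if $k=\dim Y=0$. If $k=1$, let $\pa_y$ be a unit vector field on $Y$. The flow of $h^0(\pa_y,0)$ preserves $r$ and covers the flow of $\pa_y$. It therefore extends continuously over $Y$, and by Lemma \ref{lem:conn} it defines a regular fibering.

Let $k\geq2$. By Theorem \ref{thm:rigid} it suffices to show that there is no regular fibering at a point $p$ where $X$ is rigid. Suppose that there is one. Choose $x_i\to p$ in $X_\reg$ such that $e(x_i)$ converges. The leaf through $x_i$ is closed in $H(U\times\Gamma)$. Let $Z_i$ be its part in the open ball of radius $r(x_i)^2$ about $x_i$. Definition \ref{def:rigid}, with $\Pi=T_pY$, gives $k\geq k+c-1$. This contradicts $c\geq2$.
\end{proof}

\section{The classes carried by Whitney cycles}\label{sec:hom}

In this section $X$ is a compact oriented Whitney stratified pseudomanifold of dimension $n$. We assume that all its singular strata have depth one, so that $Y=X_\sing$ is a disjoint union of closed manifolds. The dimension $k$ and the codimension $c$ may vary from one component to another. We also assume that $X$ is {\bf normal}, meaning that its links are connected.

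\begin{defn}
A class $\gamma\in H_d(X)$ is {\bf almost cohomological} if there is a finite set $E\subset Y$ such that the restriction of $\gamma$ to $X\setminus E$ lies in the image of
\[
 \cap[X]:H^{n-d}(X\setminus E)\longrightarrow H_d(X\setminus E).
\]
These classes form a subgroup. Let $G_d(X)$ be its sum with the image of $H_d(Y)\to H_d(X)$.
\end{defn}

The group $G_d(X)$ is defined topologically, and so it is the same in all realizations.

\begin{thm}\label{thm:homology}
Let $2\leq d\leq n$.
\begin{enumerate}
\item Every class in $G_d(X)$ is represented by a Whitney cycle with smooth strata.
\item If $X$ is rigid at every point of $Y$, then the class of every Whitney $d$-cycle lies in $G_d(X)$.
\end{enumerate}
Consequently a class is represented by a Whitney cycle in every realization of $X$ if and only if it lies in $G_d(X)$.
\end{thm}

The last assertion follows from (1), (2) and Theorem \ref{thm:rigid} with $C=Y$.

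\subsection{The obstruction}

\begin{proof}[Proof of Theorem \ref{thm:homology}\,{\rm(2)}]
Let $(W,\gamma)$ be a Whitney $d$-cycle. Let $W_1$ be the closure of $W\cap X_\reg$, and let $\Sigma=W_1\cap Y$. The set $\Sigma$ is a union of strata of $W$. Let $E$ be the union of those of dimension zero. By Corollary \ref{cor:transverse} the others have dimension at most $d-c$. Hence
\begin{equation}\label{eq:codim}
 \dim\Sigma\leq d-2,\qquad\operatorname{codim}_Y(\Sigma\setminus E)\geq n-d .
\end{equation}
In particular $H_{d-1}(\Sigma)=0$. By the Mayer-Vietoris sequence, $\gamma$ is the sum of a class $\gamma_1$ carried by $W_1$ and a class carried by $Y$. We show that $\gamma_1$ is almost cohomological.

Let an asterisk denote the removal of $E$, and let $\mathbb D$ be the dualizing complex of $X^*$. The orientation gives a distinguished triangle
\[
 \Z[n]\longrightarrow\mathbb D\longrightarrow Q\xrightarrow{\ +1\ }
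\]
whose first arrow induces the cap product with $[X]$. By normality this arrow is an isomorphism on the cohomology sheaves of degree $-n$. So $Q$ is supported on $Y^*$, and its cohomology sheaves $\mathcal H^{-i}Q$ vanish for $i\geq n$. They are locally constant on $Y^*$ by topological local triviality.

The restriction of $\gamma_1$ lies in $H_d(W_1^*)=H^{-d}_{W_1^*}(X^*;\mathbb D)$. It comes from $H^{n-d}_{W_1^*}(X^*;\Z)$ provided that $H^{-d}_{\Sigma^*}(Y^*;Q)=0$. The hypercohomology spectral sequence assembles the latter group from the groups
\[
 H^{q}_{\Sigma^*}(Y^*;\mathcal H^{-i}Q),\qquad q=i-d\leq n-d-1 .
\]
By Poincar\'e duality in $Y^*$ each of these is a homology group of $\Sigma^*$, with local coefficients, of degree $k-q$. By \eqref{eq:codim} this degree exceeds the dimension of $\Sigma^*$, so the group is zero.
\end{proof}

\subsection{Construction of cycles}

\begin{proof}[Proof of Theorem \ref{thm:homology}\,{\rm(1)}]
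Write the given class as $\gamma_1+\gamma_2$, where $\gamma_2$ comes from $Y$ and $\gamma_1$ restricts to $u\cap[X]$ on $X^*=X\setminus E$. We may assume that $E$ contains the isolated points of $Y$.

{\bf Step 1}: A radial flow at each $p\in E$.

Let $\varrho(x)=|x-p|$ and $R(x)=(x-p)/\varrho(x)$. On each stratum of $X\setminus\{p\}$ let $\xi'$ be the tangential component of $R$. Then $\xi'-R\to0$ at $p$, by \eqref{eq:b} on $X_\reg$ and by smoothness on $Y$. If $p$ is isolated in $Y$, put $\xi=\xi'$.

Otherwise consider the field $\xi''=h^0(\xi'\circ\pi,0)$ on $X_\reg\cap\{r\leq2\varrho^2\}$. By Lemma \ref{lem:conn} it also satisfies $\xi''-R\to0$ at $p$. Put $\xi=\xi'$ on $Y\setminus\{p\}$. On $X_\reg$ let $\xi$ be a smooth convex combination of the two fields, equal to $\xi''$ where $r\leq\varrho^2$ and to $\xi'$ where $r\geq2\varrho^2$. Then
\begin{equation}\label{eq:radial}
 \xi-R\longrightarrow0\quad\text{at }p .
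\end{equation}
Near $Y\setminus\{p\}$ the flow of $\xi$ preserves $r$ and commutes with $\pi$. So the flows on the strata fit together into a continuous flow.

Choose $\varrho_0$ so small that $\xi\varrho\geq\frac12$ on $\{0<\varrho<2\varrho_0\}$, and that these neighborhoods are disjoint for different $p\in E$. Each orbit there meets $L=X\cap\{\varrho=\varrho_0\}$ exactly once. Let $q$ be the resulting retraction onto $L$. It is continuous, it is smooth on each stratum, and it satisfies $q\pi q=q\pi$ near $Y\setminus\{p\}$.

{\bf Step 2}: A smooth map invariant under the flow.

Let $X_0$ be the complement in $X$ of the sets $\{\varrho<\varrho_0\}$. The maps $q$ define a deformation retraction $f_0:X^*\to X_0$. Thus the compact set $X_0$ is a Euclidean neighborhood retract. Choose an open set $\Omega\subset\R^N$ which retracts onto it. Then $u=f_0^*\widetilde u$ for some $\widetilde u\in H^{n-d}(\Omega)$.

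Let $\kappa$ be a cutoff function equal to $1$ near $0$, with very small support. Define $g:L\to\R^N$ by
\[
 g(x)=\big(1-\kappa(r)\big)x+\kappa(r)\,q\pi(x),
\]
or by $g(x)=x$ if $p$ is isolated in $Y$. Near $Y\setminus\{p\}$ we have $gq=q\pi$, which is the restriction of a smooth map on an open subset of $\R^N$. Define $f:X^*\to\R^N$ to be $gq$ where $\varrho\leq\varrho_0$, and the inclusion outside slightly larger neighborhoods of the points of $E$. In the thin shells between them, interpolate linearly with a smooth function of $\varrho$.

Then $f$ is locally the restriction of a smooth ambient map, and near $E$ it is invariant under the flow. It can be made as uniformly close to $f_0$ as we wish. So its image is relatively compact in $\Omega$, and $f^*\widetilde u=u$.

{\bf Step 3}: The cycle.

Choose a locally finite linear triangulation of $\Omega$, and let $\Delta$ be its skeleton of codimension $n-d$. The complement of $\Delta$ deformation retracts onto the dual skeleton of dimension $n-d-1$. Hence $\widetilde u$ comes from a class with support in $\Delta$.

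Choose a smooth triangulation of $Y$ in which each point of $E$ is interior to a simplex of top dimension. By Sard's theorem we can add a small constant vector to $f$ so that its restrictions to $X_\reg$, and to the open simplices of $Y$ with $E$ removed, are transverse to all open simplices of $\Delta$. Put
\[
 W_1=f^{-1}(\Delta)\cup E,\qquad W=W_1\cup Y^{(d)},
\]
where $Y^{(d)}$ is the $d$-skeleton of $Y$. These sets are compact and have dimension at most $d$.

The partition of $X$ into $X_\reg$ and the open simplices of $Y$ satisfies \eqref{eq:b}. So does the partition of $\Omega$ into $\Omega\setminus\Delta$ and the open simplices of $\Delta$. Transverse preimages and transverse intersections preserve \eqref{eq:b}; see \cite[Chapter I, \S1]{GWPL}. We thus obtain a finite partition of $W\setminus E$ into smooth manifolds which satisfies \eqref{eq:b}. Near $p\in E$ its pieces are tangent to $\xi$, so by \eqref{eq:radial} they are regular over $p$. Passing to connected components makes $W$ a Whitney substratified set.

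Finally, $u$ comes from a class with support in $f^{-1}(\Delta)$, so $u\cap[X]$ comes from $H_d(W_1\setminus E)$. Since $d\geq2$, removing $E$ changes neither $H_d(W_1)$ nor $H_d(X)$. Hence $\gamma_1$ is carried by $W_1$. The class $\gamma_2$ is carried by $Y^{(d)}$, and so $\gamma_1+\gamma_2$ is carried by $W$.
\end{proof}

\subsection{An algebraic example}

Let $V=\{z_0z_1=z_2z_3\}\subset\C P^4$ be the quadric cone, and let $D=\{z_0=z_2=0\}\subset V$, a plane through its vertex. Embed $\C P^1\times\C P^4$ smoothly in a Euclidean space.

\begin{cor}\label{cor:quadric}
The normal projective variety $X=\C P^1\times V$ has arbitrarily small regular deformations in which no nonzero multiple of the algebraic class $[\C P^1\times D]\in H_6(X)$ is represented by a Whitney cycle.
\end{cor}

\begin{proof}
Here $n=8$ and $Y\cong\C P^1$, so $H_6(Y)=0$. A cohomology class of positive degree vanishes on small contractible open sets. Hence every element of $G_6(X)$ has zero image in the local homology of $X$ at a general point of $Y$.

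This local homology group is $H_3(L)$, where $L$ is the link of the vertex of $V$. The links of the planes in the ruling containing $D$ are the fibers of an $S^3$-bundle $L\to S^2$. By the Gysin sequence the fiber generates $H_3(L)\cong\Z$. So $[\C P^1\times D]$ maps to a generator, and none of its nonzero multiples lies in $G_6(X)$. Now apply Theorems \ref{thm:rigid} and \ref{thm:homology}.
\end{proof}

\begin{thebibliography}{GWPL76}

\bibitem[ABP25]{ABP}
P.~Albin, M.~Banagl, and P.~Piazza.
\newblock Smooth atlas stratified spaces, K-homology orientations and Gysin maps. Part 1.
\newblock Preprint, arXiv:2505.14952, 2025.

\bibitem[Cza12]{Cza}
M.~Czapla.
\newblock Definable triangulations with regularity conditions.
\newblock {\em Geom. Topol.}, 16:2067--2095, 2012.

\bibitem[Fer86]{Fer}
M.~Ferrarotti.
\newblock Volume on stratified sets.
\newblock {\em Ann. Mat. Pura Appl. (4)}, 144:183--201, 1986.

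\bibitem[GWPL76]{GWPL}
C.~G. Gibson, K.~Wirthm\"uller, A.~A. du~Plessis, and E.~J.~N. Looijenga.
\newblock {\em Topological stability of smooth mappings}.
\newblock Lecture Notes in Mathematics 552. Springer, 1976.

\bibitem[Gor76]{Gor76}
R.~M. Goresky.
\newblock {\em Geometric cohomology and homology of stratified objects}.
\newblock Ph.D. thesis, Brown University, 1976.

\bibitem[Gor78]{Gor78}
R.~M. Goresky.
\newblock Triangulation of stratified objects.
\newblock {\em Proc. Amer. Math. Soc.}, 72:193--200, 1978.

\bibitem[Gor81]{Gor81}
R.~M. Goresky.
\newblock Whitney stratified chains and cochains.
\newblock {\em Trans. Amer. Math. Soc.}, 267:175--196, 1981.

\bibitem[GM80]{GM}
M.~Goresky and R.~MacPherson.
\newblock Intersection homology theory.
\newblock {\em Topology}, 19:135--162, 1980.

\bibitem[Gro96]{Gro}
M.~Gromov.
\newblock Carnot-Carath\'eodory spaces seen from within.
\newblock In {\em Sub-Riemannian geometry}, Progr. Math. 144, pages 79--323. Birkh\"auser, 1996.

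\bibitem[LeD13]{LeD}
E.~Le~Donne.
\newblock Lipschitz and path isometric embeddings of metric spaces.
\newblock {\em Geom. Dedicata}, 166:47--66, 2013.

\bibitem[Mat12]{Mat}
J.~Mather.
\newblock Notes on topological stability.
\newblock {\em Bull. Amer. Math. Soc. (N.S.)}, 49:475--506, 2012.

\bibitem[MPT24]{MPT}
C.~Murolo, A.~du~Plessis, and D.~Trotman.
\newblock On the smooth Whitney fibering conjecture.
\newblock {\em J. Lond. Math. Soc. (2)}, 110, 2024.

\bibitem[MT]{MT}
C.~Murolo and D.~Trotman.
\newblock Whitney cellulation of Whitney stratified sets and Goresky's homology conjecture.
\newblock Preprint.

\bibitem[Nas56]{Nas}
J.~Nash.
\newblock The imbedding problem for Riemannian manifolds.
\newblock {\em Ann. of Math. (2)}, 63:20--63, 1956.

\bibitem[PP17]{PP}
A.~Parusi\'nski and L.~P\u{a}unescu.
\newblock Arc-wise analytic stratification, Whitney fibering conjecture and Zariski equisingularity.
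\newblock {\em Adv. Math.}, 309:254--305, 2017.

\bibitem[Shi05]{Shi}
M.~Shiota.
\newblock Whitney triangulations of semialgebraic sets.
\newblock {\em Ann. Polon. Math.}, 87:237--246, 2005.

\bibitem[Teu81]{Teu}
M.~Teufel.
\newblock Abstract prestratified sets are $(b)$-regular.
\newblock {\em J. Differential Geom.}, 16:529--536, 1981.

\bibitem[Tro20]{Tro}
D.~Trotman.
\newblock Stratification theory.
\newblock In {\em Handbook of geometry and topology of singularities I}, pages 243--273. Springer, 2020.

\bibitem[Whd40]{Whd}
J.~H.~C. Whitehead.
\newblock On $C^1$-complexes.
\newblock {\em Ann. of Math. (2)}, 41:809--824, 1940.

\bibitem[Whi65]{Whi65}
H.~Whitney.
\newblock Local properties of analytic varieties.
\newblock In {\em Differential and combinatorial topology}, pages 205--244. Princeton Univ. Press, 1965.

\end{thebibliography}

\end{document}
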